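\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\LL}{{\cal L}}
\newcommand{\m}{{\bf m}}
\newcommand{\fp}{{\rm f.p.}\!}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Convex polyhedral surfaces, Platonic solids and maxima of determinants of Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove an explicit upper bound for the determinant of the Laplacian on an arbitrary convex polyhedral surface with at most $n$ vertices. It follows that the regular tetrahedron, octahedron and icosahedron are the unique global maximizers of the determinant among surfaces of given area with $4$, $6$ and $12$ equal conical angles. They remain the unique maximizers when the angles vary, provided that the area is large in terms of the smallest angle; some such condition is necessary. The bound is asymptotically sharp as $n\to\infty$, and nearly extremal surfaces consist mostly of nearly equilateral triangles. We also obtain a sharp Onofri-type inequality for $n$ point charges on the sphere. The proofs use no computer calculations.

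\section{Introduction}

Onofri \cite{On} and Osgood, Phillips and Sarnak \cite{OPS} showed that the determinant of the Laplacian singles out the round sphere: among smooth metrics of given area on $S^2$, the round one has the largest determinant. The elementary counterparts of smooth convex surfaces are boundaries of convex polyhedra, whose metrics are flat with finitely many conical points. It is natural to ask whether the determinant singles out the regular polyhedra in the same way.

Formulas for the determinant on polyhedral surfaces are available in every genus. They are due to Aurell and Salomonson \cite{AS} in genus zero, to Klochko and Kokotov \cite{KK} in genus one and to Kokotov \cite{Kok} in higher genus. Kalvin \cite{Kal1} proved a general comparison formula that includes the dependence on the conical angles. These formulas do not show where the determinant is largest, since they contain the area, which is a transcendental function of the conical points.

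The extremal problem is raised at the end of \cite{KK}. At that time it had been solved only for four conical points of angle $\pi$ \cite{KoKo}, where it reduces to the problem for flat tori. Later Kalvin studied doubly covered isosceles triangles \cite{Kal2}. He found that the equilateral one is a minimum for small area and a local maximum for large area, and that the determinant tends to infinity when an angle tends to zero. He also proved that the Platonic solids are stationary points of the determinant \cite{Kal3}. We know of no published global result for polyhedra with more than four vertices.

Our first main result is inequality (\ref{main}), valid for every convex polyhedral surface. It implies Theorem \ref{T2}, which identifies the regular tetrahedron, octahedron and icosahedron as global maximizers, both for fixed equal angles and for variable angles. The second main result, Theorem \ref{T3}, restates the case of equal angles as an inequality for point configurations on the sphere. From it we deduce that (\ref{main}) is asymptotically sharp.

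Onofri's inequality bounds the determinant by the Liouville action of a trial conformal factor. We obtain this factor by folding the potential of a spherical metric on the hexagonal torus onto the Voronoi cells of the polyhedron. Combining a cell inequality with Euler's formula goes back to Fejes T\'oth \cite{FT}, and the folding is close in spirit to Dubinin's dissymmetrization \cite{Dub}. Non-radial trial potentials on Voronoi sectors were recently used for the planar Coulomb energy in \cite{OAI}, and then by Muratov and Simon \cite{MS}. There the field equation is linear, the charges are equal, and the cell inequality is verified by interval arithmetic. Here the equation is nonlinear, the charges are arbitrary, and the cell inequality follows from two monotonicity properties and plane geometry.

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line, and $x_+=\max(x,0)$.

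\section{Convex polyhedral surfaces}

\subsection{Conical angles}

Fix $n\ge4$. A {\it convex polyhedral surface with at most $n$ vertices} is a sphere $\LL$ with distinct marked points $P_1,\dots,P_n$ and a metric $\m$ that is flat outside these points and has conical angle $\alpha_k=2\pi(1+\beta_k)\in(0,2\pi]$ at $P_k$. Marked points with $\alpha_k=2\pi$ are regular and may be placed anywhere. We write $A$ for the area, $r_k$ for the distance to $P_k$, and $r=\min_k r_k$. Put
$$p_k=\frac{2\pi}{\alpha_k},\qquad \tau_k=p_k-1,\qquad p=\frac n{n-2},\qquad \tau=p-1=\frac2{n-2}\in(0,1].$$
By the Gauss--Bonnet formula,
\begin{equation}\label{GB}
\sum_k\alpha_k=2\pi(n-2),\qquad \sum_k\alpha_k\tau_k=4\pi .
\end{equation}
Thus the angles are equal if and only if all $p_k=p$, that is, if and only if the quantity
$$Q=\sum_k\alpha_k(\tau_k-\tau)^2=2\pi\sum_k\frac{(p_k-p)^2}{p_k}=2\pi\sum_k(p_k-p)$$
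vanishes.

Some integrals below diverge logarithmically at $r=0$. The symbol $\fp\int$ stands for the constant term, as $r_0\to0$, of the integral over $\{r>r_0\}$.

\subsection{Delaunay triangles and Voronoi sectors}\label{sectors}

The marked points determine a Voronoi decomposition of $\LL$ and a dual Delaunay triangulation (see \cite{BS}). The latter need not be simplicial or unique; we fix any choice. It has $2(n-2)$ Euclidean triangles and $3(n-2)$ edges.

Take an oriented Delaunay edge issuing from $P_k$. Let $\hat R_1,\hat R_2$ be the circumradii of the two adjacent triangles and $\phi_1,\phi_2$ their angles opposite to the edge, so that $\phi_1+\phi_2\le\pi$. The two circumcentres are the ends of the dual Voronoi edge. The (possibly degenerate) triangle $S$ with this base and apex $P_k$ is called a {\it sector}. Its lateral sides have lengths $\hat R_i$ and make signed angles $\pi/2-\phi_i$ with its altitude. The $6(n-2)$ sectors tile $\LL$, and in each of them $r$ is the distance to the apex. Two sectors with a common base are mirror images of each other.

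The {\it core} of $S$ is the triangle with the same apex whose base is the part of the base of $S$ where $r\le2$. Let $R_1,R_2$ be its lateral sides and $\theta_1,\theta_2$ their signed angles with the altitude. Then
\begin{equation}\label{core}
0<R_i\le2,\qquad|\theta_i|<\pi/2,\qquad \theta_1+\theta_2\ge0,\qquad R_1\cos\theta_1=R_2\cos\theta_2 .
\end{equation}
The rest of $S$ consists of two triangles with apex angles $\eta_i=\pi/2-\phi_i-\theta_i\ge0$. If the core is empty, we set $R_i=2$, $\theta_i=0$, and let each $\eta_i$ be half the apex angle of $S$. In all cases put
$$t_i=\theta_i-\frac\pi6,\qquad d_0=\sum_{i=1}^2\big((2-R_i)^2+t_i^2\big),\qquad d(S)=d_0+\eta_1^2+\eta_2^2 .$$
Clearly $R_i=\min(\hat R_i,2)$ and
\begin{equation}\label{angles}
t_i=\frac\pi3-\phi_i\ \ \hbox{if }\hat R_i\le2,\qquad\quad \Big(\phi_i-\frac\pi3\Big)^2\le C\,d(S)\ \ \hbox{always}.
\end{equation}

\section{Convex polyhedra and determinants of Laplacians}

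\subsection{Determinants of Laplacians}

Let $\det\Delta^\m$ be the $\zeta$-regularized determinant of the Friedrichs Laplacian on $(\LL,\m)$, with the zero mode omitted. Write $\m=e^{2\varphi}\m_0$, where $\m_0$ is a round metric of curvature one with area element $dA_0$. In a holomorphic parameter $x$ centred at $P_k$, let $\m=|x|^{2\beta_k}e^{2\varphi_k}|dx|^2$ and $\m_0=e^{2\psi_k}|dx|^2$. Kalvin's comparison formula (\cite{Kal1}, Theorem 1.1) reads
\begin{equation}\label{Kal}
\log\frac{\det\Delta^\m}{A}={\bf c}-\frac1{12\pi}\int\varphi\,dA_0+\frac16\sum_k\beta_k\Big(\frac{\varphi_k(0)}{1+\beta_k}-\psi_k(0)\Big)-\sum_k{\cal C}(\beta_k).
\end{equation}
Here ${\bf c}=\frac12-4\zeta'(-1)-\log4\pi$ is the value of the left-hand side for $\m_0$, and
$${\cal C}(\beta)=2\zeta_B'(0;\beta+1,1,1)-2\zeta'(-1)-\frac{\beta^2\log2}{6(\beta+1)}-\frac\beta{12}+\frac12\log(\beta+1),$$
where $\zeta$ and $\zeta_B$ are the Riemann and Barnes double zeta-functions. We need only that ${\cal C}$ is real-analytic for $\beta>-1$, vanishes at $0$ and tends to $+\infty$ as $\beta\to-1$ (see \cite{Kal1,Kal3}).

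Put $e_1=\Gamma(1/3)^6/(3\cdot2^{14/3}\pi^2)=0.4915\ldots$ and define two functions by
\begin{align}
\gamma(x)&=\frac{(x-1)^2}{6x}\log x-{\cal C}\Big(\frac1x-1\Big), && x\ge1,\nonumber\\
e^{2a(x)}&=4x^2e_1^x\,\frac{\Gamma(1-x/6)^2}{\Gamma(1+x/6)^2}\prod_{j\in\{1,5,7,11\}}\frac{\Gamma\big(\frac{j+x}{12}\big)}{\big|\Gamma\big(\frac{j-x}{12}\big)\big|}, && 1<x\le2.\label{a}
\end{align}
With $A_n=6\sqrt3\,(n-2)$, define $D_n(A)$ by
\begin{equation}\label{Dn}
\log\frac{D_n(A)}A={\bf c}+n\gamma(p)+\frac13+\frac{n-2}3\int_1^pa(x)\,dx-\frac{n-1}{3(n-2)}\log\frac A{A_n}.
\end{equation}

\begin{theorem}\label{T1}
There are absolute constants $c_0,C_0>0$ such that, for every $n\ge4$ and every convex polyhedral surface with at most $n$ vertices,
\begin{equation}\label{main}
\log\frac{\det\Delta^\m}{D_n(A)}\le-\frac1{12}\sum_{k=1}^n\frac{(p_k-p)^2}{p_k}\log\frac A{C_0\,n\,p_k^2}\;-\;\frac{c_0}{n^2}\sum_\phi\Big(\phi-\frac\pi3\Big)^2 .
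\end{equation}
The last sum runs over all angles of all Delaunay triangles.
\end{theorem}

\begin{theorem}\label{T2}
Let $C_1=4\pi^2eC_0$. Suppose that a convex polyhedral surface with at most $n$ vertices satisfies one of the conditions
\begin{itemize}
\item[{\rm(a)}] $\alpha_1=\dots=\alpha_n$;
\item[{\rm(b)}] $A\ge C_1n/\min_k\alpha_k^2$.
\end{itemize}
Then $\det\Delta^\m\le D_n(A)$. Equality holds if and only if $n=4$, $6$ or $12$ and the surface is isometric to that of a regular tetrahedron, octahedron or icosahedron, respectively.
\end{theorem}

\begin{remark}\label{scale}{\rm
By (\ref{Kal}), under homotheties $\det\Delta^\m/A$ is proportional to $A$ raised to the power $-\frac1{12}\sum(p_k-p_k^{-1})$. Hence $\det\Delta^\m/D_n(A)$ is proportional to $A^{-Q/24\pi}$, and the validity of (\ref{main}) does not depend on the scale. It also follows that every surface with unequal angles violates $\det\Delta^\m\le D_n(A)$ once it is made small enough. So a lower bound on the area is needed in (b). This bound must depend on the smallest angle, because at fixed area the determinant is unbounded already on doubly covered triangles \cite{Kal2}.}
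\end{remark}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

We first prepare three tools: a variational bound for the determinant, a model potential, and an inequality for plane triangles. We then use them to construct and estimate a trial function.

\subsubsection{Onofri's inequality}

Call a function $u$ {\it admissible} if it is locally Lipschitz outside the marked points and $u-\tau_k\log r_k$ is Lipschitz near each $P_k$. Let $u[k]$ be the value of this difference at $P_k$, and put
$${\cal S}(u)=\fp\int_\LL|\nabla u|^2+2\sum_k\alpha_k\tau_k\,u[k].$$
Integrals over $\LL$ are taken with respect to $\m$ unless $dA_0$ is written.

\begin{lemma}\label{Ono}
If $u$ is admissible and $\int_\LL e^{2u}=4\pi$, then
$$\log\frac{\det\Delta^\m}A\le{\bf c}+\sum_k\gamma(p_k)+\frac{{\cal S}(u)}{12\pi},$$
with equality if the metric $e^{2u}\m$ is round.
\end{lemma}

{\bf Proof.} Let $u_*=-\varphi$. In a distinguished parameter at $P_k$ we have $\varphi_k=0$ and $|x|=(r_k/p_k)^{p_k}$. So $u_*=\psi_k+\tau_k\log(r_k/p_k)$ is admissible, and $\psi_k(0)=u_*[k]+\tau_k\log p_k$. Since ${\rm div}\,\nabla u_*=-e^{2u_*}$, Green's formula gives
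$${\cal S}(u_*)=\int u_*\,dA_0+\sum_k\alpha_k\tau_ku_*[k].$$
As $\alpha_k\tau_k=-2\pi\beta_k$, formula (\ref{Kal}) is precisely the asserted equality for $u_*$. For $u=u_*+\chi$, Green's formula gives
$${\cal S}(u)-{\cal S}(u_*)=\int|\nabla\chi|^2+2\int\chi\,dA_0 .$$
By Onofri's inequality \cite{On} this is at least $4\pi\log\big(\frac1{4\pi}\int e^{2\chi}dA_0\big)=0$. $\Box$

\subsubsection{The hexagonal torus with one conical point}

Let $T$ be the triangle with vertices $O=0$, $E=\sqrt3$, $F=\sqrt3+i$ in the plane of $z=x+iy=re^{i\omega}$. Twelve copies of $T$ form the Voronoi hexagon of the lattice $\Lambda=2\sqrt3\,({\mathbb Z}+e^{\pi i/3}{\mathbb Z})$. The Weierstrass function $\wp$ of $\Lambda$ maps $T$ conformally onto the angle $-\pi/3\le\arg\wp\le0$, with $\wp(F)=0$. Its value at $E$ is the number $e_1<1/2$ above, since $\wp'^2=4(\wp^3-\wp(E)^3)$ gives $\wp(E)=B(\frac16,\frac12)^2/108$.

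Let $f$ map $T$ conformally onto the spherical triangle with angles $p\pi/6$, $\pi/2$, $\pi/3$ at the images of $O,E,F$, with $f(O)=0$. Here $p=1+\tau$ may be any number in $(1,2]$. Put
$$v=\log\frac{2|f'|}{1+|f|^2}.$$
By reflection in the sides of $T$, the function $v$ extends smoothly to ${\mathbb C}\setminus\Lambda$. Its normal derivative vanishes on the sides of $T$, so $\nabla v=0$ at $E$ and $F$. Moreover,
$$v_{xx}+v_{yy}=-e^{2v},\qquad \int_{{\mathbb C}/\Lambda}e^{2v}=2\pi\tau,\qquad v=\tau\log r+O(1)\ \ (r\to0).$$
The Schwarzian derivative $\{f,z\}=2(v_{zz}-v_z^2)$ is an elliptic function with leading term $(1-p^2)/2z^2$. By the sixfold symmetry it equals $-2q\wp$, where $q=(p^2-1)/4\in[\tau/2,3\tau/4]$. In terms of $w=e^{-v}$ this says
\begin{equation}\label{w}
w_{zz}=q\wp\,w .
\end{equation}
On a side of $T$ with unit tangent ${\bf e}\in{\mathbb C}$, the two equations for $v$ give the ordinary differential equation
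\begin{equation}\label{ode}
2v''=v'^2-e^{2v}-4q{\bf e}^2\wp,\qquad\hbox{equivalently}\qquad 4(\sqrt w)''=(e^{2v}+4q{\bf e}^2\wp)\sqrt w .
\end{equation}
For any function $u$ put
$$H[u]=|\nabla u|^2-e^{2u}+\mu,\qquad \mu=\frac{\pi(p^2-1)}{6\sqrt3},$$
and let $\lambda(y)=H[v](\sqrt3+iy)$ for $0\le y\le1$.

\begin{lemma}\label{mono}
The following hold uniformly in $p\in(1,2]$.
\begin{itemize}
\item[{\rm(i)}] $\int_0^1\lambda\,dy=0$ and $-\lambda'(y)\ge c\,\tau^2y(1-y)$.
\item[{\rm(ii)}] On $T$ one has $v(x+iy)\le v(\sqrt3+iy)$ and $H[v](x+iy)\ge\lambda(y)$.
\item[{\rm(iii)}] On $T$ one has $e^{2v}\le e^{2v(F)}\le C\tau$ and $|\nabla(v-\tau\log r)|\le C\tau$.
\end{itemize}
\end{lemma}

{\bf Proof.} (i) Restrict all functions to $EF$, with primes denoting $d/dy$. The function $\Pi(y)=\wp(\sqrt3+iy)$ decreases strictly from $e_1$ to $0$. Integrating $z\wp\,dz$ around the hexagon gives $\int_0^1\Pi=\pi/(6\sqrt3)$. By (\ref{ode}), $2v''=\lambda-\mu+4q\Pi$, and therefore $\int_0^1\lambda=0$.

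We next bound $v(E)$ from below. Let $\sigma(y)=\int_0^ye^v$. Then $\sigma_1=\sigma(1)<\pi/2$ is a leg of the spherical triangle, so $\cos\sigma_1=\frac2{\sqrt3}\cos\frac{p\pi}6$ and
$$0.6\,\tau\le\sin^2\sigma_1=\frac13\Big(1-2\cos\frac{p\pi}3\Big)\le C\tau .$$
The lower bound holds because the $p$-derivative of the middle expression is at least $\pi\sqrt3/9$ on $[1,2]$. By (\ref{ode}) the function $W=\sqrt w\,e^{i\sigma/2}$ satisfies $W''+q\Pi W=0$. So $\chi=\Re W/W(0)$ is a positive solution with $\chi(0)=1$ and $\chi'(0)=0$, whence
$$1\ge\chi\ge1-\frac{qe_1y^2}2\ge1-\frac{3\tau}{16}\,y .$$
In particular $w\ge w(E)\chi^2\ge w(E)/2$ on $EF$. Also $(2\tan\frac\sigma2)'=e^{v(E)}\chi^{-2}$, so that $2\tan\frac{\sigma_1}2\le e^{v(E)}/(1-3\tau/16)$. Since $2\tan\frac{\sigma_1}2\ge\sin\sigma_1/(1-\frac14\sin^2\sigma_1)$, we obtain
\begin{equation}\label{vE}
e^{2v(E)}\ge0.6\,\tau\Big(\frac{1-3\tau/16}{1-3\tau/20}\Big)^2\ge0.6\,\tau\Big(\frac{65}{68}\Big)^2>0.54\,\tau .
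\end{equation}

The function $w=|W|^2$ satisfies $w'''+4q\Pi w'=-2q\Pi'w\ge0$, and $w'(0)=w'(1)=0$. As $4q\Pi<3/2<\pi^2$, the maximum principle gives $w'\le0$. Hence $w'''\ge q|\Pi'|w(E)$. Integrating against the Dirichlet Green function of $[0,1]$, we get $-w'\ge c\tau w(E)y(1-y)$, and so
\begin{equation}\label{vy}
v'\ge c\,\tau\,y(1-y).
\end{equation}
Now put $Z=2(e^{2v}-v'')=3e^{2v}-v'^2-4q\Pi$. Differentiation gives
$$\lambda'=-v'Z,\qquad Z'=v'(4e^{2v}+Z)-4q\Pi' .$$
By (\ref{vE}), $Z(0)\ge1.62\,\tau-1.5\,\tau$. Since $Z$ increases as long as it is positive, $Z\ge0.12\,\tau$ on $[0,1]$. Together with (\ref{vy}) this proves (i).

(ii) By (\ref{w}), $w_{xy}=-2qw\,\Im\wp\ge0$ in $T$. On $OF$ we have ${\bf e}^2\wp\ge0$, so by (\ref{ode}) the function $\sqrt w$ is convex there and decreases towards its critical point $F$. Thus $w_x\le0$ on $OF$, and $w_{xy}\ge0$ gives $w_x\le0$ in all of $T$.

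Write $\hat w=w(\sqrt3+iy)$. We have shown that $w\ge\hat w$, and $w_{xy}\ge0$ also gives $w_y\le\hat w'\le0$. Further, $\hat w'^2<1$, because $(\hat w'^2-1)/\hat w^2=\lambda-\mu\le\lambda(0)-\mu<0$. Hence
$$H[v]-\mu=\frac{|\nabla w|^2-1}{w^2}\ge\frac{\hat w'^2-1}{w^2}\ge\frac{\hat w'^2-1}{\hat w^2}=\lambda(y)-\mu .$$

(iii) By the above, $e^v\le e^{v(F)}\le2e^{v(E)}\le2\sigma_1\le C\sqrt\tau$. Let $G=\log r+O(1)$ be the Green function of ${\mathbb C}/\Lambda$. The Laplacian of $v-\tau G$ is bounded by $C\tau$ on this fixed torus, and hence so is its gradient. $\Box$

\medskip
Put
$$J=\fp\int_TH[v],\qquad M=\fp\int_0^2H[v](re^{\pi i/6})\,r\,dr,\qquad \rho_0(\omega)=\frac{\sqrt3}{\cos\omega_+}.$$

\begin{lemma}\label{ray}
For $0\le\omega\le\pi/6$,
$$\fp\int_0^{\rho_0(\omega)}H[v](re^{i\omega})\,r\,dr\ge M-\int_{\sqrt3\tan\omega}^1\lambda(y)\,y\,dy,$$
with equality for $\omega=0$.
\end{lemma}

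{\bf Proof.} Let $I(\omega)=\fp\int_0^{\rho_0}(H[v]-2v_\omega^2/r^2)\,r\,dr$. By the equation for $v$, the $\omega$-derivative of the integrand is $2\partial_r(rv_rv_\omega)$. On $EF$ we have $v_r=v_y\sin\omega$ and $v_\omega=\rho_0v_y\cos\omega$, while $\rho_0'=\rho_0\tan\omega$. Therefore, with $y=\sqrt3\tan\omega$,
$$I'(\omega)=2\rho_0^2v_y^2\sin\omega\cos\omega+(\lambda-2v_y^2\cos^2\omega)\rho_0^2\tan\omega=\lambda\rho_0\rho_0'=\lambda(y)\,y\,\frac{dy}{d\omega}.$$
It remains to note that $v_\omega=0$ for $\omega=0$ and for $\omega=\pi/6$. $\Box$

\begin{lemma}\label{value}
One has $v=\tau\log r+a(p)+o(1)$ as $r\to0$, and
\begin{equation}\label{val}
12J-6\sqrt3\,\mu+4\pi\tau a(p)=4\pi\int_1^pa(x)\,dx .
\end{equation}
\end{lemma}

{\bf Proof.} The function $X=e_1^3/\wp^3\sim e_1^3z^6$ maps $T$ onto a half-plane and sends $O,E,F$ to $0,1,\infty$. By Schwarz's formula for the triangle map, $f=NX^{p/6}F_p(X)/F_{-p}(X)$ with a constant $N$, where
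$$F_{\pm p}(X)={}_2F_1\Big(\frac{1\pm p}{12},\frac{5\pm p}{12};1\pm\frac p6;X\Big).$$
Near $X=1$ write $F_{\pm p}=b_{\pm}+b'_{\pm}\sqrt{1-X}+O(1-X)$. Gauss's connection formula gives
$$b_\pm b'_\pm=\Gamma(\tfrac12)\Gamma(-\tfrac12)\,\Gamma(1\pm p/6)^2\Big/\prod_{j\in\{1,5,7,11\}}\Gamma\big(\tfrac{j\pm p}{12}\big).$$
The monodromy of $f$ around $X=1$ is a rotation of the sphere, so its fixed points $Nb_+/b_-$ and $Nb'_+/b'_-$ are antipodal. Thus $|N|^2=|b_-b'_-/b_+b'_+|$. Since $e^v\sim2p|N|e_1^{p/2}r^\tau$, we arrive at (\ref{a}).

To prove (\ref{val}) we differentiate in $p$, as in \cite{ZZ}. Integrals below are over ${\mathbb C}/\Lambda$, and a dot denotes $d/dp$. Green's formula gives $\fp\int|\nabla v|^2=\int ve^{2v}-2\pi\tau a$, so the left-hand side of (\ref{val}) equals
$$\int ve^{2v}+2\pi\tau(a-1).$$
This tends to $0$ as $p\to1$, by (\ref{a}) and Lemma \ref{mono}(iii). Green's formula for $v$ and $\dot v=\log r+\dot a+o(1)$ gives $\int(2v-1)\dot ve^{2v}=2\pi(a-\tau\dot a)$, and $\int\dot ve^{2v}=\pi$. Hence the derivative of the last display is
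$$2\pi(a-\tau\dot a)+2\pi+2\pi(a-1)+2\pi\tau\dot a=4\pi a.\qquad\Box$$

\subsubsection{An inequality for plane triangles}

Consider any triangle with parameters (\ref{core}), and put $\delta=-(t_1+t_2)/2\le\pi/6$. Its apex angle is $\pi/3-2\delta$. The bisector of this angle, of length $\rho_b$, cuts it into two halves. Place them in the plane as the triangles $T_1,T_2$, where $T_j$ has vertices $0$, $R_je^{\pi i/6}$, $\rho_be^{i\delta}$. The side of $T_j$ opposite to $0$ lies on a line
\begin{equation}\label{line}
x\cos t_j-y\sin t_j={\rm const},
\end{equation}
and $|T_1|+|T_2|=\frac14\sum R_j^2\sin2\theta_j$. For $0\le s\le1$ define
$$\lambda_s(y)={\bf 1}_{\{y<s\}}-s,\qquad g_s(R)=\frac{(1-s)R^2}4+\frac{(R-2s)_+^2}8,\qquad \kappa(s)=\int_0^{\delta_+}(3-s^2\cot^2\omega)_+\,d\omega,$$
$$\Phi(s)=\sqrt3\,s(1-s)+\kappa(s)+\sum_{j=1}^2\Big(g_s(R_j)\,t_j-\int_{T_j}\lambda_s(y)\,dx\,dy\Big).$$

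\begin{lemma}\label{geom}
One has $\Phi\ge0$ on $[0,1]$. Moreover, $\Phi\ge c\,d_0$ on at least one of the intervals $[\frac18,\frac14]$, $[\frac12,\frac34]$.
\end{lemma}

{\bf Proof.} We may assume $\theta_1\ge\theta_2$, so that $\theta_1\ge|\theta_2|$ and $R_1\ge R_2$. The nonzero vertices of $T_j$ have heights $R_j/2$ and $Y=\rho_b\sin\delta$. Put $s_*=\min(Y_+,R_2/2)$ and $l_j=(R_j-2s)_+$.

{\it Step 1. For $s\ge s_*$ we have $\Phi(s)\ge G_1+G_2$, where}
$$G_j=\frac{\sqrt3}2s(1-s)+g_s(R_j)t_j-\frac{1-s}4R_j^2\sin2\theta_j+\frac{l_j^2}8(\sqrt3-\tan t_j)$$
{\it and the last term is omitted if $l_j=0$.}

Note that $\int_{T_j}\lambda_s=(1-s)|T_j|-|T_j\cap\{y>s\}|$. If $t_2>-\pi/2$, then $Y\le R_2/2$ by (\ref{line}), so $s\ge Y_+$. In this case $T_j\cap\{y>s\}$ is a triangle of area $l_j^2(\sqrt3-\tan t_j)/8$, and the claim follows from $\kappa\ge0$.

If $t_2\le-\pi/2$, then $Y\ge R_2/2$, so $l_2=0$. Also $\delta>0$ and $t_1>0$. By (\ref{line}), $\rho_b\cos\delta\le R_1\cos\frac\pi6\le\sqrt3$, that is, $Y\le\sqrt3\tan\delta$. We now have
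$$|T_1\cap\{y>s\}|=\frac{l_1^2}8(\sqrt3-\tan t_1)-\frac12(Y-s)_+^2(\cot\delta-\tan t_1),$$
and the subtracted term is at most
$$\frac12(\sqrt3\tan\delta-s)_+^2\cot\delta=\frac12\int_0^\delta\frac{(3-s^2\cot^2\omega)_+}{\cos^2\omega}\,d\omega\le\frac23\,\kappa(s).$$
The claim follows again.

{\it Step 2. For $s\ge s_*$ we have $G_1+G_2\ge c\,s(1-s)^2d_0$.}

Let $\Psi(\theta)=\frac{\sqrt3}2+t-\sin2\theta$, where $t=\theta-\pi/6$. Then
$$G_j=\frac{\sqrt3}8\big[(1-s)(4s-R_j^2)+l_j^2\big]+\frac{1-s}4R_j^2\Psi(\theta_j)-\frac{l_j^2}8(\tan t_j-t_j).$$
The square bracket equals $s(2-R_j)^2$ if $R_j\ge2s$, and is at least $4s(1-s)^2$ otherwise. The last term, with its sign, is nonnegative if $t_j\le0$. Since $R_j\le2$, we have $l_j^2\le(1-s)R_j^2$. Therefore
$$G_j\ge\frac{\sqrt3}8s(1-s)^2(2-R_j)^2+\frac{1-s}4R_j^2\tilde\Psi(\theta_j),\qquad \tilde\Psi(\theta)=\Psi(\theta)-\frac{\tan t_+-t_+}2 .$$
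The function $\Psi$ decreases on $[-\frac\pi6,\frac\pi6]$, increases on $[\frac\pi6,\frac\pi2]$, and has a nondegenerate minimum $0$ at $\frac\pi6$. For $0\le t\le\pi/3$,
$$\tilde\Psi'=\sqrt3\sin2t+2\sin^2t-\tfrac12\tan^2t\ge\sqrt3\sin2t .$$
Thus $\tilde\Psi(\theta)\ge ct^2$ for $\theta\ge-\pi/6$, which proves the claim if $\theta_2\ge-\pi/6$.

Suppose $\theta_2<-\pi/6$. Then $\Psi(\theta_2)=2\Psi(0)-\Psi(-\theta_2)\ge2\Psi(0)-\Psi(\theta_1)$, and $\tan t_1-t_1\le\sqrt3-\pi/3=2\Psi(0)$. Hence
$$R_1^2\tilde\Psi(\theta_1)+R_2^2\tilde\Psi(\theta_2)\ge R_2^2\big(\tilde\Psi(\theta_1)+\Psi(\theta_2)\big)\ge R_2^2\,\Psi(0).$$
This suffices, because $\Psi(0)>0$, $(2-R_2)^2+R_2^2\ge2$ and $d_0\le C$.

{\it Step 3. For $0\le s\le s_*$ we have $\Phi(s)\ge s(s_*^2-s^2)/6$.}

We may assume $s_*>0$, so that $\delta>0$ and $t_2<0$. Then
$$\Phi(0)=3\delta+\tfrac38(R_1^2t_1+R_2^2t_2)\ge3\delta-\tfrac34R_1^2\delta\ge0,$$
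and $\Phi(s_*)\ge0$ by the previous steps. On $[0,s_*]$ we have $\int_{T_j}\lambda_s=\frac12s^2(\cot\delta-\sqrt3)-s|T_j|$. Hence, up to an affine function of $s$, the function $\Phi$ equals $\kappa(s)-s^2(\delta+\cot\delta)$. The function $\kappa$ is $C^1$ and vanishes for $s\ge\sqrt3\tan\delta$, while for smaller $s$
$$\kappa(s)=3\delta-\sqrt3\,s+s^2(\delta+\cot\delta)-(3+s^2)\arctan\frac s{\sqrt3}.$$
So either $\Phi''=-2(\delta+\cot\delta)$ or $\Phi''\le-2\arctan(s/\sqrt3)$. In both cases $\Phi''\le-s$, and the claim follows.

The three steps show that $\Phi\ge0$. For the second assertion use Step 3 on $[\frac18,\frac14]$ if $s_*\ge\frac12$, and Steps 1 and 2 on $[\frac12,\frac34]$ otherwise. $\Box$

\subsubsection{Folding}

Extend $v$ from $T$ to the region $\{r\le2,\ -\pi/3\le\omega\le\pi/6\}$ by
$$\tilde v=v\big(\min(x,\sqrt3)+iy\big)\quad(\omega\ge0),\qquad\qquad\tilde v=v\big(\min(r,\sqrt3)\big)\quad(\omega\le0),$$
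and put $\lambda(y)=\lambda(0)$ for $y<0$. By Lemma \ref{mono}(ii), the function
$$K=H[\tilde v]-\lambda(y)$$
is nonnegative. It vanishes for $r>\rho_0(\omega)$. By Lemma \ref{mono}(ii),(iii),
\begin{equation}\label{K}
K\ge|\nabla\tilde v|^2-|\nabla v(\sqrt3+iy_+)|^2\ge\frac{\tau^2}{r^2}-\frac{C\tau^2}r\qquad(r\le1).
\end{equation}

For a point of $\LL$ lying in a core, let $\psi$ be the angle at the apex between this point and the nearer lateral side of the core. Outside the cores put $\psi=0$. Define
$$U=\tilde v\big(\min(r,2)\,e^{i(\pi/6-\psi)}\big).$$
On the lateral sides of all sectors, $U$ is one and the same function of $r$. Across the bases it is continuous by mirror symmetry. So $U$ is locally Lipschitz outside the marked points, and near each $P_k$ the function $U-\tau\log r$ is Lipschitz with value $a(p)$ at $P_k$. On the two halves of a core, $U$ is the restriction of $\tilde v$ to $T_1$ and $T_2$.

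Consider a ray from the apex of a core to its base. Let $\rho$ be its length and $\omega=\pi/6-\psi$, and let $d\vartheta$ be the angular measure on the set of such rays in all cores. Put
$${\cal R}=\int d\vartheta\int_\rho^2K(re^{i\omega})\,r\,dr\ge0 .$$

\begin{proposition}\label{fold}
For every convex polyhedral surface with at most $n$ vertices,
$$\fp\int_\LL H[U]\le12(n-2)J-c\,\tau^2\sum_Sd(S)-{\cal R}.$$
\end{proposition}

{\bf Proof.} By Lemma \ref{mono}(i),
\begin{equation}\label{nu}
\lambda=\int_0^1\lambda_s\,d\nu(s),\qquad d\nu=-\lambda'(s)\,ds\ge c\tau^2s(1-s)\,ds .
\end{equation}
Let $k(\omega)=\fp\int_0^2K(re^{i\omega})\,r\,dr$. Since $\int_T\lambda_s=\frac{\sqrt3}2s(1-s)$,
$$\int_0^{\pi/6}k\,d\omega=J-\frac{\sqrt3}2\int s(1-s)\,d\nu .$$
For $0<\omega\le\pi/6$, direct integration in the two cases $s\ge\sqrt3\tan\omega$ and $s<\sqrt3\tan\omega$ gives
$$\int_{\sqrt3\tan\omega}^1\lambda_s(y)\,y\,dy+\int_0^{\rho_0}\lambda_s(r\sin\omega)\,r\,dr=g_s(2)-\frac12(3-s^2\cot^2\omega)_+ .$$
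By Lemma \ref{ray}, therefore,
$$k(\omega)\ge M-\int\Big(g_s(2)-\frac12(3-s^2\cot^2\omega)_+\Big)d\nu\quad(\omega>0),\qquad k(\omega)=M-\int g_s(2)\,d\nu\quad(\omega\le0).$$
Thus, for either sign of $\delta$,
$$2\int_\delta^{\pi/6}k\,d\omega\le2J-2\delta M+\int\big(2\delta g_s(2)-\sqrt3\,s(1-s)-\kappa(s)\big)\,d\nu .$$

Fix a sector $S$, and let ${\cal R}_S$ be its contribution to ${\cal R}$. The finite part of the integral of $H[U]$ over its core equals
$$\int_{T_1}\lambda+\int_{T_2}\lambda+2\int_\delta^{\pi/6}k\,d\omega-{\cal R}_S .$$
Put $g(R)=\int(g_s(R)-g_s(2))\,d\nu$. Since $2\delta=-t_1-t_2$, this expression is at most
$$2J-2\delta M+g(R_1)t_1+g(R_2)t_2-\int\Phi\,d\nu-{\cal R}_S .$$
This includes the empty core, for which $\delta=\pi/6$. By Lemma \ref{geom} and (\ref{nu}), $\int\Phi\,d\nu\ge c\tau^2d_0$.

The rest of $S$ contributes $(\eta_1+\eta_2)M+\lambda(1)\,|S\cap\{r>2\}|$, and $\lambda(1)=-\int s\,d\nu\le-c\tau^2$. If $\theta_j\ge\pi/12$ and $\eta_j>0$, then $R_j=2$ and
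$$|S\cap\{r>2\}|\ge2\int_0^{\eta_j}\Big(\frac{\cos^2\theta_j}{\cos^2(\theta_j+\eta)}-1\Big)d\eta\ge2\eta_j^2\tan\frac\pi{12}.$$
If $\theta_j<\pi/12$, then $\eta_j^2\le\pi^2\le Cd_0$. Denoting the apex angle of $S$ by $\alpha(S)$, we conclude that
\begin{equation}\label{sec}
\fp\int_SH[U]\le2J+\Big(\alpha(S)-\frac\pi3\Big)M+\sum_{j=1}^2g(R_j)t_j-c\tau^2d(S)-{\cal R}_S .
\end{equation}

Now sum over the $6(n-2)$ sectors. The terms containing $M$ cancel by (\ref{GB}). By (\ref{angles}) and $g(2)=0$,
$$g(R_j)t_j=g\big(\min(\hat R_j,2)\big)\Big(\frac\pi3-\phi_j\Big).$$
Each angle of each Delaunay triangle occurs twice in the sum. The three angles of one triangle come with the same circumradius and add up to $\pi$, so these terms cancel too. $\Box$

\subsubsection{Unequal angles}

If $Q=0$, the function $U$ is admissible. In general its singularities must be corrected. For $0<\eps<1$ put
$$\xi(r)=\min\Big(\log\frac r\eps,\,0\Big),\qquad V=U-\tau\xi(r),\qquad b=\min_k\tau_k\xi(r_k),\qquad u=V+b .$$
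The function $u$ is admissible, with $u[k]=a(p)-(\tau_k-\tau)\log\eps$ whenever $\tau_k>0$. It coincides with $U$ outside the union $B$ of the balls $B_k=\{r_k<\eps\}$. By Lemma \ref{mono}(iii),
\begin{equation}\label{V}
|\nabla V|\le C\tau,\qquad e^{2V}\le C\tau\qquad\hbox{on }B .
\end{equation}

\begin{lemma}\label{corr}
With $C$ independent of $\eps$, the quantity
$$\Xi={\cal S}(u)-\int_\LL e^{2u}-\fp\int_\LL\big(|\nabla U|^2-e^{2U}\big)-8\pi a(p)$$
satisfies $\ \Xi\le{\cal R}+C\eps\tau^2\sum_Sd(S)+C\eps^{-1}Q$.
\end{lemma}

{\bf Proof.} Shortest paths do not pass through conical points of angle less than $2\pi$. Hence the circle $\{r_k=t\}$ has length at most $\alpha_kt$, and
$$\fp\int|\nabla b|^2\le\sum_k\alpha_k\tau_k^2\log\eps .$$
Integration along the rays of the sectors gives
$$\fp\int|\nabla\xi(r)|^2=\sum_k\alpha_k\log\eps-\int\Big(\log\frac\eps\rho\Big)_+d\vartheta .$$
Using (\ref{GB}) and the value of $u[k]$, we obtain
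\begin{equation}\label{Xi}
\Xi\le Q\log\frac1\eps+\tau^2\int\Big(\log\frac\eps\rho\Big)_+d\vartheta+\int_B\Theta,
\end{equation}
where
$$\Theta=2\nabla V\cdot\nabla\big(b-\tau\xi(r)\big)+e^{2V}\big(e^{2\tau\xi(r)}-e^{2b}\big).$$

Call $P_k$ {\it crowded} if some sector with apex $P_k$ has a point with $r\le\eps$ on its base. Such a sector has $R_1\cos\theta_1\le1$, so $d(S)\ge c$. Hence the number $n'$ of crowded points is at most $C\sum d(S)$. By (\ref{K}), the second term in (\ref{Xi}) is at most ${\cal R}+C\eps\tau^2n'$.

If $P_k$ is not crowded, then $B_k$ is a standard cone and is disjoint from all the other balls. By (\ref{V}),
$$|\Theta|\le C\tau\sum_k(\tau+\tau_k)\big(r_k^{-1}+|\xi(r_k)|\big){\bf 1}_{B_k}.$$
So the integral of $\Theta$ over the union of the crowded balls is at most
$$C\eps\tau\sum_{\rm crowded}\alpha_k(\tau+\tau_k)\le C\eps(\tau^2n'+Q).$$

It remains to treat a ball $B_k$ that is not crowded. There $b=\tau_k\xi(r)$, and convexity of the exponential gives $\Theta\le2(\tau_k-\tau)(V_r/r-\xi e^{2U})$. Along each radius of $B_k$ the function $U$ equals $v(re^{i\omega})$ with $\omega=(\pi/6-\psi)_+$. Thus
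$$\int_{B_k}\Theta\le(\tau_k-\tau)\int_0^{\alpha_k}h(\omega(\vartheta))\,d\vartheta,\qquad h(\omega)=2\int_0^\eps\Big(v_r-\frac\tau r-r\xi e^{2v}\Big)(re^{i\omega})\,dr .$$
We have $|h|\le C\tau$. Also $\int_0^{\pi/6}h\,d\omega=0$, as one sees by testing the equation for $v-\tau\log r$ against $\xi$. Consequently a sector $S$ contributes to $\int h\,d\vartheta$ at most
$$C\tau\min\big(\alpha(S),\,|\delta|+\eta_1+\eta_2\big)\le C\tau\sqrt{\alpha(S)\,d(S)}$$
in absolute value. For the last inequality, note that $\alpha(S)<\pi/6$ forces $\delta>\pi/12$ and hence $d(S)\ge c$. Finally,
$$C\tau|\tau_k-\tau|\sqrt{\alpha(S)d(S)}\le\eps\tau^2d(S)+C\eps^{-1}\alpha(S)(\tau_k-\tau)^2,$$
and summation over the sectors completes the proof. $\Box$

\subsubsection{Proof of Theorem \ref{T1}}

Fix $\eps$, an absolute constant, so small that the coefficient $C\eps$ in Lemma \ref{corr} is at most half the constant $c$ in Proposition \ref{fold}.

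By Remark \ref{scale} we may rescale $\m$. Construct $u$ for each of the metrics $t^2\m$, $t>0$. At every unmarked point $u$ depends continuously on $t$, and $e^{2u}\le C\tau$. So $\int e^{2u}$ is continuous in $t$ and tends to $0$ as $t\to0$. Outside the set $\{r<2\}$, whose area is at most $4\pi(n-2)$, we have
$$e^{2u}=e^{2v(F)}\ge\frac{2\pi\tau}{6\sqrt3}=\frac{4\pi}{A_n},$$
since the maximum of $e^{2v}$ is at least its mean. Hence $\int e^{2u}\to\infty$ as $t\to\infty$. We may therefore choose the scale so that $\int e^{2u}=4\pi$, and then
\begin{equation}\label{area}
A\le A_n+4\pi(n-2)\le Cn .
\end{equation}
Proposition \ref{fold} and Lemma \ref{corr} give
$${\cal S}(u)\le4\pi+12(n-2)J+8\pi a(p)-\mu A+CQ-c\tau^2\sum_Sd(S).$$
By Lemma \ref{value},
$$12(n-2)J+8\pi a(p)=\mu A_n+4\pi(n-2)\int_1^pa(x)\,dx .$$
Moreover $\mu(A-A_n)\ge\mu A_n\log(A/A_n)$ and $\mu A_n=4\pi(n-1)/(n-2)$. Substituting into Lemma \ref{Ono} and comparing with (\ref{Dn}), we get
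\begin{equation}\label{almost}
\log\frac{\det\Delta^\m}{D_n(A)}\le\sum_k\big(\gamma(p_k)-\gamma(p)\big)+CQ-c\tau^2\sum_Sd(S).
\end{equation}

For $x\ge1$ and $1<p\le2$ we have
$$\gamma(x)-\gamma(p)+p^2\gamma'(p)\Big(\frac1x-\frac1p\Big)\le\frac{(x-p)^2}x\Big(\frac16\log x+C\Big).$$
For $x\le4$ this is Taylor's formula. For $x\ge4$ it holds because ${\cal C}$ is bounded below on $(-1,0]$, $(x-1)^2\le(x-p)^2+2x$ and $(x-p)^2/x\ge x/4$. Put $x=p_k$ and sum over $k$; the terms with $\gamma'(p)$ cancel by (\ref{GB}). Now (\ref{main}) follows from (\ref{almost}), (\ref{area}) and (\ref{angles}). $\Box$

\subsubsection{Proof of Theorem \ref{T2}}

In case (a) the first sum in (\ref{main}) vanishes. In case (b) all its logarithms are at least $1$. Hence $\det\Delta^\m\le D_n(A)$, and equality forces all $p_k=p$ and all Delaunay triangles to be equilateral.

In that case exactly $j=6(n-2)/n$ corners of triangles meet at each vertex, so $(n,j)=(4,3)$, $(6,4)$ or $(12,5)$. Replace every triangle by the equilateral spherical triangle with angles $2\pi/j$. This produces a smooth sphere of curvature one with a regular triangulation. So the triangulation is that of the tetrahedron, octahedron or icosahedron, and $\LL$ is the corresponding regular surface.

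Conversely, take one of these three surfaces with edge $2\sqrt3$. It consists of $12(n-2)$ copies of $T$, on each of which $U=v$, and $A=A_n$. The metric $e^{2U}\m$ is glued from spherical triangles with all angle sums equal to $2\pi$, so it is round. The equality case of Lemma \ref{Ono} and Lemma \ref{value} give $\det\Delta^\m=D_n(A_n)$. By Remark \ref{scale}, equality holds at every scale. $\Box$

\section{Equal angles and point configurations on the sphere}

\subsection{An Onofri inequality for point charges}

Let $x_1,\dots,x_n$ be distinct points of the unit sphere in ${\mathbb R}^3$. Put
$${\cal E}=\sum_{j\ne k}\log\frac1{|x_j-x_k|},\qquad {\cal J}=\log\bigg(\frac1{4\pi}\int_{S^2}\prod_{k=1}^n\Big(\frac{\sqrt e}2\,|x-x_k|\Big)^{-4/n}dA_0(x)\bigg).$$
The mean of $\log|x-x_k|$ over the sphere is $\log2-\frac12$, so ${\cal J}\ge0$ by Jensen's inequality. Define
$$\ell(t)=2a(1+t)-\log\frac{\pi t}{3\sqrt3},\qquad {\cal E}_n=\Big(\frac12-\log2\Big)n^2+\frac n2\log\frac{\pi\tau}{3\sqrt3\,p^2}-\frac n{\tau^2}\int_0^\tau\ell(t)\,dt .$$

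\begin{theorem}\label{T3}
For every $n\ge4$ and all distinct $x_1,\dots,x_n\in S^2$,
$${\cal E}\ge{\cal E}_n+\frac{n(n-1)}2\,{\cal J}.$$
Equality holds exactly for the M\"obius images of the vertex sets of the regular tetrahedron, octahedron and icosahedron.
\end{theorem}

{\bf Proof.} The metric $\m=\prod_k|x-x_k|^{-4/n}\,\m_0$ is flat with all $\beta_k=-2/n$, and $\log(A/4\pi)={\cal J}+2-4\log2$. Formula (\ref{Kal}) becomes
$$\log\frac{\det\Delta^\m}A={\bf c}+\frac23\Big(\log2-\frac12\Big)-\frac{2{\cal E}}{3n(n-2)}-n\,{\cal C}\Big(-\frac2n\Big).$$
Subtracting (\ref{Dn}) and using $4\pi/A_n=\pi\tau/(3\sqrt3)$, we obtain
\begin{equation}\label{id}
\log\frac{\det\Delta^\m}{D_n(A)}=\frac2{3n(n-2)}\Big({\cal E}_n+\frac{n(n-1)}2{\cal J}-{\cal E}\Big).
\end{equation}
Now apply Theorem \ref{T2}(a). For the equality case, recall that a flat conical metric is determined by its divisor up to homothety \cite{Tro}. $\Box$

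\begin{remark}{\rm
Let ${\cal F}$ be a complex binary form of degree $n$ whose roots correspond to $x_1,\dots,x_n$ under stereographic projection. The product
$$|{\rm Disc}\,{\cal F}|^{\frac2{n(n-1)}}\cdot{\rm vol}\,\{\zeta\in{\mathbb C}^2:|{\cal F}(\zeta)|\le1\}$$
equals $\exp\big({\cal J}-\frac{2{\cal E}}{n(n-1)}\big)$ up to a factor depending only on $n$. In degrees $4$, $6$ and $12$ it is therefore maximized exactly by Klein's tetrahedral, octahedral and icosahedral forms, up to linear substitutions. The analogous problem for real forms was studied by Bean \cite{Bean}.}
\end{remark}

\subsection{Polyhedra with many vertices}

By (\ref{a}), the function $\ell$ is analytic at $0$. The reflection formula for $\Gamma$ gives $\ell(0)=0$, and the classical values of $\Gamma'/\Gamma$ at multiples of $1/6$ give $\ell'(0)=\log(2^{2/3}3^{1/2}e_1)$. Hence
\begin{equation}\label{En}
{\cal E}_n=\Big(\frac12-\log2\Big)n^2-\frac n2\log n+C_*n+O(1),\qquad C_*=2\log2+\frac12\log\frac23+3\log\frac{\sqrt\pi}{\Gamma(1/3)}.
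\end{equation}
B\'etermin and Sandier (\cite{BeS}, Theorem 1.5) proved that the minimum of ${\cal E}$ equals
$$\Big(\frac12-\log2\Big)n^2-\frac n2\log n+C_{\log}n+o(n)$$
with a constant $C_{\log}\le C_*$.

\begin{corollary}\label{asym}
For every $n\ge4$ there is a convex polyhedral surface with $n$ equal angles and any prescribed area such that
\begin{equation}\label{near}
\log\det\Delta^\m\ge\log D_n(A)-o(1/n),\qquad n\to\infty .
\end{equation}
For any sequence of surfaces that satisfy (\ref{near}) and one of the conditions of Theorem \ref{T2},
$$\frac1n\sum_\phi\Big(\phi-\frac\pi3\Big)^2\to0,\qquad\quad\frac1n\sum_{k=1}^n(n\beta_k+2)^2\to0 .$$
\end{corollary}

{\bf Proof.} For the first statement, take a configuration minimizing ${\cal E}$ and use (\ref{id}), (\ref{En}) and ${\cal J}\ge0$. For the second, both terms on the right of (\ref{main}) are nonpositive, so both are $o(1/n)$. It remains to note that $(p_k-p)^2/p_k\ge(\beta_k+2/n)^2$. $\Box$

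\begin{remark}{\rm
Theorem \ref{T3} gives the explicit bound ${\cal E}\ge{\cal E}_n$ for every $n\ge4$, and hence $C_{\log}=C_*$. This value was conjectured by Brauchart, Hardin and Saff \cite{BHS} and obtained by a computer-assisted argument in \cite{OAI}. The proof above does not use that work.}
\end{remark}

\section{Summary and outlook}

Inequality (\ref{main}) is a polyhedral counterpart of the theorem of Onofri and Osgood--Phillips--Sarnak. Under either condition of Theorem \ref{T2}, it determines the maximum of the determinant exactly for $4$, $6$ and $12$ vertices. For equal angles and large $n$, it determines the logarithm of the supremum up to $o(1/n)$.

Two questions are left open. We have not computed the constant $C_1$, and it would be interesting to find the exact area above which the regular polyhedra beat all competitors whose angles exceed a given bound. For $n\notin\{4,6,12\}$ the bound $D_n(A)$ is not attained, and we do not identify the maximizers. In the first such case, $n=5$, the triangular bipyramid with equal conical angles is the natural candidate.

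\end{document}
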